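# THE BEST CONSTANTS IN KORN'S FIRST INEQUALITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best constant in Korn's first inequality in $L^p$ is found for all $1<p<\infty$ and all dimensions $n\ge2$. For the antisymmetric part of the gradient it equals $\max\{p-1,(p-1)^{-1}\}$. For the full gradient an explicit formula is given, which has two regimes when $p<2$. The trace-free inequality and the weak type inequality for $p=1$ are also obtained with their best constants.

2020 *Mathematics Subject Classification.* 35A23, 74B05, 42B20

**Contents.** 1. Introduction. 2. Strain and rotation of a vector field. 3. Integral inequalities for multipliers of second order. 4. Test fields. 5. The best constants.

## 1 Introduction

Korn's first inequality bounds the gradient $Du$ of a vector field vanishing on the boundary by its symmetric part $Eu$. It is the basic coercivity estimate of elasticity and of the theory of viscous fluids, and the size of its constant is a classical question, see, e.g., [F], [H], [LM]. In $L^2$, an integration by parts gives the best constant $\sqrt2$. In $L^1$ the inequality is false [O], [CFM]. For the remaining finite $p$ it follows from Calderón–Zygmund theory, which does not identify the constant.

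The closest earlier work known to us is that of Cassese [C]. He showed that the best constant in the estimate of the antisymmetric part $Au$ by $Eu$ lies between $p^*-1$ and $\sqrt3\,(p^*-1)$, where
$$p^*:=\max\{p,\ p/(p-1)\}.$$
He also related its exact value to Morrey's problem on rank-one convexity and quasiconvexity. The upper bound rests on Burkholder's martingale inequalities [B1], [B2]. The martingale counterpart of the estimate for the full gradient was studied by Boros, Janakiraman and Volberg [BJV] and by Ivanisvili [Iv], who discovered that it has two regimes for $p<2$.

In the present paper we determine both constants. We prove that
$$\|Au\|_p\le(p^*-1)\|Eu\|_p,\qquad \|Du\|_p\le K_p\|Eu\|_p,$$
and that neither can be improved. Here $K_p=\sqrt{1+(p-1)^2}$ for $p\ge2$, while for $p<2$ it is the maximum of an elementary function of one variable, see (5.2). More generally, we describe all $p$-homogeneous integral inequalities between $|Eu|$ and $|Au|$ which are monotone in $|Au|$. The constants do not depend on the dimension or the domain, and they do not change if $Eu$ is replaced by its trace-free part.

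The upper bounds use no martingales. They come from a vector-valued obstacle problem of the type considered in [Br], together with Kato's inequality [K]. The idea of replacing the Calderón–Zygmund decomposition by an obstacle problem is due to Ouyang, Spector and Stockdale [OSS], who used it to prove a weak type bound for the Riesz transform. We show that such a decomposition controls the whole of the weak type function of Burkholder and Šverák [B2], [S]. The passage from this function to $L^p$ is taken from [BM]. The lower bounds use staircase laminates, as in [CFM], [BSV], [C].

## 2 Strain and rotation of a vector field

In this section we fix the notation and express the two parts of the gradient through each other.

### 2.1 Notation

Let $n\ge2$. Matrices carry the Hilbert–Schmidt norm $|\cdot|$, and $\|F\|_p^p:=\int|F|^p\,dx$. The Lebesgue measure of a set $\Omega$ is denoted by $|\Omega|$. We write $(a\otimes b)_{ij}=a_ib_j$ and $(Du)_{ij}=\partial_ju_i$, and set
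$$Eu:=\tfrac12(Du+Du^{\mathsf T}),\qquad Au:=\tfrac12(Du-Du^{\mathsf T}).$$
To treat the classical and the trace-free inequality together, we fix $\theta\in[0,1]$ and put
$$E_\theta u:=Eu-\frac\theta n(\operatorname{div}u)I,\qquad Gu:=(Au,\ c\operatorname{div}u),\qquad c:=\Big(1-\frac{2\theta-\theta^2}{n}\Big)^{1/2}.$$
Thus $E_0=E$, and $E_1$ is the trace-free strain. We have $|E_\theta u|^2=|Eu|^2-(1-c^2)(\operatorname{div}u)^2$ and $c^2\ge1-1/n\ge1/2$. Hence, pointwise,
$$|Au|\le|Gu|,\qquad |Du|^2\le|E_\theta u|^2+|Gu|^2.\tag{2.1}$$

Until Section 4 we work on a flat torus $\mathbb T$, the quotient of $\mathbb R^n$ by a lattice. Every compactly supported field on $\mathbb R^n$ can be regarded as a field on a large torus.

### 2.2 Multipliers of second order

**Definition 2.1.** Let $V,W$ be finite-dimensional Euclidean spaces. Let
$$Q(\xi)=\sum_{j,k=1}^nQ_{jk}\,\xi_j\xi_k,$$
where $Q_{jk}\colon V\to W$ are linear maps and the operator norm of $Q(\xi)$ is at most $|\xi|^2$. The Fourier multiplier $T\colon L^2(\mathbb T;V)\to L^2(\mathbb T;W)$ with symbol $Q(\xi)/|\xi|^2$ for $\xi\neq0$, and $0$ for $\xi=0$, will be called a *contraction of second order*.

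Such an operator satisfies
$$\|Tf\|_2\le\|f\|_2,\qquad T\Delta w=\sum_{j,k}Q_{jk}\,\partial_j\partial_kw,\quad w\in H^2(\mathbb T;V).\tag{2.2}$$
Its adjoint $T^*$ is again a contraction of second order.

**Proposition 2.1.** *There is a contraction of second order $T$ such that, for all $u\in C^\infty(\mathbb T;\mathbb R^n)$,*
$$Gu=TE_\theta u,\qquad E_\theta u=T^*Gu.$$
*In particular, $\|Gu\|_2=\|E_\theta u\|_2$.*

*Proof.* Let $V$ be the space of symmetric matrices, and $W$ the direct sum of the space of antisymmetric matrices and $\mathbb R$. Put
$$N(\xi):=c^{-1}\Big(\xi\otimes\xi-\frac\theta n|\xi|^2I\Big),\qquad Q(\xi)F:=\big(F\xi\otimes\xi-\xi\otimes F\xi,\ \langle F,N(\xi)\rangle\big).$$
Let $|\xi|=1$, so that $|N(\xi)|=1$. Denote by $b$ the component of $F\xi$ orthogonal to $\xi$, and let $\tau:=\langle F,N(\xi)\rangle$. Then
$$F=(b\otimes\xi+\xi\otimes b)+\tau N(\xi)+F'$$
with three mutually orthogonal terms, and $Q(\xi)F=(b\otimes\xi-\xi\otimes b,\ \tau)$. Therefore
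$$|Q(\xi)F|^2=2|b|^2+\tau^2=|F|^2-|F'|^2,$$
so $Q$ defines a contraction of second order.

Now take $F=\frac12(a\otimes\xi+\xi\otimes a)-\frac\theta n(a\cdot\xi)I$ with $a\in\mathbb R^n$. Then $2b=a-(a\cdot\xi)\xi$, $\tau=c\,a\cdot\xi$ and $F'=0$. Hence
$$Q(\xi)F=\big(\tfrac12(a\otimes\xi-\xi\otimes a),\ c\,a\cdot\xi\big).$$
Since $Q(\xi)$ is a contraction which preserves the norm of this $F$, we also have $Q(\xi)^*Q(\xi)F=F$. Applying these identities to the Fourier coefficients of $u$ gives the statement. $\blacksquare$

## 3 Integral inequalities for multipliers of second order

This section contains the estimates from which all our upper bounds follow.

### 3.1 A decomposition of vector-valued functions

**Lemma 3.1.** *Let $f\in L^2(\mathbb T;V)$ have mean zero. Then*
$$f=g-\Delta w,\qquad |g|\le1\ \text{a.e.},\qquad w\in H^2(\mathbb T;V),$$
*where the set $\Omega:=\{w\ne0\}$ satisfies*
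$$|\Omega|\le\int_\Omega|f|\,dx.\tag{3.1}$$

*Proof.* On $H^1(\mathbb T;V)$ consider the continuous convex functional
$$J(w):=\int_{\mathbb T}\Big(\tfrac12|\nabla w|^2+|w|-\langle f,w\rangle\Big)dx.$$
As $f$ has mean zero, the Poincaré inequality gives $|\int\langle f,w\rangle\,dx|\le C\|\nabla w\|_2$. The sublevel sets of $J$ are therefore bounded in $H^1$, and $J$ has a minimizer $w$. Put
$$\ell(v):=\int_{\mathbb T}\big(\langle f,v\rangle-\langle\nabla w,\nabla v\rangle\big)dx,\qquad v\in H^1(\mathbb T;V).$$

From $J(w+tv)\ge J(w)$ and $|w+tv|\le|w|+t|v|$ we get, as $t\downarrow0$, that $\ell(v)\le\|v\|_1$. Hence $\ell(v)=\int\langle g,v\rangle\,dx$ for some $g$ with $|g|\le1$ a.e. This means that $\Delta w=g-f\in L^2$, and so $w\in H^2$.

Differentiating $J((1+t)w)$ at $t=0$ gives $\int\langle g,w\rangle\,dx=\|w\|_1$. Thus $g=w/|w|$ a.e. on $\Omega$.

Finally, take $v=(\delta+|w|^2)^{-1/2}w$ with $\delta>0$. For each $j$,
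$$\langle\partial_jw,\partial_jv\rangle=\frac{|\partial_jw|^2}{(\delta+|w|^2)^{1/2}}-\frac{\langle w,\partial_jw\rangle^2}{(\delta+|w|^2)^{3/2}}\ge0.$$
Consequently,
$$\int_\Omega\frac{|w|}{(\delta+|w|^2)^{1/2}}\,dx=\ell(v)\le\int_{\mathbb T}\langle f,v\rangle\,dx\le\int_\Omega|f|\,dx.$$
Letting $\delta\downarrow0$, we obtain (3.1). $\blacksquare$

### 3.2 Burkholder's functions

For $x,y\ge0$ and $1<p<\infty$, we recall the functions
$$\Lambda(x,y):=\begin{cases}y^2-x^2,&x+y\le1,\\ 1-2x,&x+y>1,\end{cases}\qquad U_p(x,y):=\big(y-(p^*-1)x\big)(x+y)^{p-1}.$$
The two expressions in the definition of $\Lambda$ differ by $y^2-(1-x)^2$. It follows that
$$\Lambda(x,y)\le1-2x\quad\text{for all }x,y,\qquad \Lambda(x,y)\le y^2-x^2\quad\text{if }x\le1.\tag{3.2}$$

**Proposition 3.1.** *Let $T$ be a contraction of second order, and let $f\in L^2(\mathbb T;V)$ have mean zero. Then*
$$\int_{\mathbb T}\Lambda(|f|,|Tf|)\,dx\le0.$$

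*Proof.* Take $g,w,\Omega$ from Lemma 3.1. The gradient of a Sobolev function vanishes a.e. on its zero set [GT, Lemma 7.7]. We apply this to the components of $w$ and then to those of $\nabla w$. Thus all second derivatives of $w$ vanish a.e. on $\Omega^c$. By (2.2),
$$f=g,\qquad Tf=Tg\qquad\text{a.e. on }\Omega^c.$$
In particular, $|f|\le1$ a.e. on $\Omega^c$, and
$$\int_{\Omega^c}|Tf|^2\,dx\le\|Tg\|_2^2\le\|g\|_2^2\le\int_{\Omega^c}|f|^2\,dx+|\Omega|.$$
Together with (3.2) and (3.1), this yields
$$\int_{\mathbb T}\Lambda(|f|,|Tf|)\,dx\le\int_{\Omega^c}\big(|Tf|^2-|f|^2\big)dx+\int_\Omega(1-2|f|)\,dx\le2|\Omega|-2\int_\Omega|f|\,dx\le0.\quad\blacksquare$$

**Theorem 3.1.** *For $1<p<\infty$ and $u\in C^\infty(\mathbb T;\mathbb R^n)$, we have*
$$\int_{\mathbb T}U_p(|E_\theta u|,|Gu|)\,dx\le0.\tag{3.3}$$

*Proof.* Write $X=|E_\theta u|$ and $Y=|Gu|$. Both $E_\theta u$ and $Gu$ have mean zero. Propositions 2.1 and 3.1, applied to $u/t$, give for every $t>0$
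$$\int\Lambda\Big(\frac Xt,\frac Yt\Big)dx\le0,\qquad\int\Lambda\Big(\frac Yt,\frac Xt\Big)dx\le0,\qquad\int(Y^2-X^2)\,dx=0.\tag{3.4}$$
The last relation settles the case $p=2$.

Let $1<p<2$. Splitting the integral at $s=x+y$, we compute
$$\int_0^\infty t^{p-1}\Lambda\Big(\frac xt,\frac yt\Big)dt=s^{p-1}\Big(\frac{x+y}p-\frac{2x}{p-1}+\frac{y-x}{2-p}\Big)=\frac{2\,U_p(x,y)}{p(2-p)}.$$

Let $p>2$, and put $\widetilde\Lambda(x,y):=y^2-x^2+\Lambda(y,x)$. This function vanishes for $x+y\le1$ and equals $y^2-x^2-2y+1$ otherwise. Hence
$$\int_0^\infty t^{p-1}\widetilde\Lambda\Big(\frac xt,\frac yt\Big)dt=s^{p-1}\Big(\frac{y-x}{p-2}-\frac{2y}{p-1}+\frac{x+y}p\Big)=\frac{2\,U_p(x,y)}{p(p-1)(p-2)}.$$

In both cases the integral of the absolute value of the integrand is at most $C_p(x+y)^p$. So Fubini's theorem applies, and (3.3) follows from (3.4). $\blacksquare$

## 4 Test fields

We now derive a necessary condition for an integral inequality to hold. From here on, $\mathcal O$ is an arbitrary nonempty open subset of $\mathbb R^n$.

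### 4.1 Laminates

First, we recall a standard construction. A *splitting* replaces an atom $m\delta_M$ of a measure on matrices by $m\lambda\delta_{M'}+m(1-\lambda)\delta_{M''}$, where $\lambda\in[0,1]$, $M=\lambda M'+(1-\lambda)M''$, and $M'-M''$ has rank at most one. A part of an atom may be split in the same way. By a *laminate* we mean a probability measure obtained from $\delta_0$ by finitely many splittings.

**Lemma 4.1** ([MS, Lemma 3.2]). *Let $\sum_j\lambda_j\delta_{M_j}$ be a laminate with distinct $M_j$, and let $B$ be an open cube. For each sufficiently small $\delta>0$ there is a Lipschitz field $u$, vanishing on $\partial B$, such that*
$$|\{x\in B:\ |Du(x)-M_j|<\delta\}|=\lambda_j|B|\qquad\text{for all }j.$$

For a fixed sign $\varepsilon=\pm1$, we will use the trace-free matrices
$$M(\alpha,\beta):=\sqrt2\,(\alpha\,e_1\otimes e_2+\varepsilon\beta\,e_2\otimes e_1).$$
Their symmetric and antisymmetric parts have the norms
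$$|M^{\rm s}|=|\alpha+\varepsilon\beta|,\qquad|M^{\rm a}|=|\alpha-\varepsilon\beta|.\tag{4.1}$$
These norms are unchanged when $\alpha$ and $\beta$ are interchanged. Changing only one of $\alpha,\beta$ changes $M$ by a matrix of rank one.

### 4.2 A staircase

**Proposition 4.1.** *Let $1<p<\infty$, and let $H$ be a continuous function on $[0,\infty)^2$ which is homogeneous of degree $p$. Let $\Phi$ be a continuous function on matrices such that $\Phi(M)=H(|M^{\rm s}|,|M^{\rm a}|)$ whenever $\operatorname{tr}M=0$. Suppose that $\int\Phi(Du)\,dx\le0$ for all Lipschitz fields with compact support in $\mathcal O$. Then*
$$\int H(s,1-s)\,\nu(ds)\le0\tag{4.2}$$
*for every probability measure $\nu$ on $[0,1]$ which is carried by at most two points and has mean $1/p^*$.*

*Proof.* By Lemma 4.1, the integral of $\Phi$ with respect to any laminate is nonpositive. Take $\varepsilon=1$ if $p\le2$ and $\varepsilon=-1$ if $p>2$. In both cases
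$$\gamma:=\int\varepsilon(2s-1)\,\nu(ds)=1-\frac2p.$$
We identify $M(\alpha,\beta)$ with the point $(\alpha,\beta)$. Fix an integer $k_0>p$, and split $\delta_0$ into four equal atoms at $(\pm k_0,\pm(k_0-1))$. Only the atom with positive coordinates will be split further.

Suppose that mass $m_k$ sits at a point whose coordinates are $k$ and $k-1$, in some order. We split the coordinate $k-1$ into the values $k+1$ and $\gamma k$. The first value receives the fraction
$$q_k=\frac{k-1-\gamma k}{k+1-\gamma k}=\frac{k-p/2}{k+p/2}\in(0,1)$$
of the mass. This gives the atom of mass $m_{k+1}=q_km_k$ for the next step.

The value $\gamma k$ is split once more, into the values $\varepsilon(2s-1)k$ with $s$ distributed according to $\nu$. By (4.1), at the resulting points we have $|M^{\rm s}|=2ks$ and $|M^{\rm a}|=2k(1-s)$.

Since $\log q_k=-p/k+O(k^{-2})$, the numbers $k^pm_k$ lie between two positive constants. We stop the construction at step $L$. The last atom and the three initial ones contribute $O(1)$ to the integral of $\Phi$, uniformly in $L$. Hence
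$$\Big(\sum_{k=k_0}^{L-1}(2k)^p\,m_k\,\frac p{k+p/2}\Big)\int H(s,1-s)\,\nu(ds)\le C,$$
with $C$ independent of $L$. The sum diverges as $L\to\infty$, and (4.2) follows. $\blacksquare$

## 5 The best constants

In this section we show that the bounds of Sections 3 and 4 agree. The integral of a continuous $p$-homogeneous function of $Du$ depends continuously on $u\in W^{1,p}$. So (3.3) extends by density to $W^{1,p}_0(\mathcal O;\mathbb R^n)$. All statements hold for every $n\ge2$ and $\theta\in[0,1]$, the classical Korn inequality being the case $\theta=0$.

### 5.1 Homogeneous inequalities between strain and rotation

**Theorem 5.1.** *Let $1<p<\infty$. Let $H$ be continuous on $[0,\infty)^2$, homogeneous of degree $p$, and nondecreasing in its second argument. The following are equivalent:*

1) *$\int_{\mathcal O}H(|E_\theta u|,|Au|)\,dx\le0$ for all $u\in W_0^{1,p}(\mathcal O;\mathbb R^n)$;*

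2) *(4.2) holds for all $\nu$ as in Proposition 4.1;*

3) *$H\le\kappa U_p$ for some $\kappa\ge0$.*

*Proof.* Proposition 4.1 shows that 1) implies 2). If 3) holds, then
$$H(|E_\theta u|,|Au|)\le H(|E_\theta u|,|Gu|)\le\kappa\,U_p(|E_\theta u|,|Gu|),$$
and Theorem 3.1 gives 1).

Assume 2), and put $\sigma:=1/p^*$ and $h(s):=H(s,1-s)$. Taking $\nu=\delta_\sigma$, we see that $h(\sigma)\le0$. For $t\in(\sigma,1]$, monotonicity and homogeneity give
$$h(t)\le H(t,(p^*-1)t)=(t/\sigma)^ph(\sigma)\le0.$$
For $0\le s<\sigma<t\le1$, condition 2) says that $(t-\sigma)h(s)+(\sigma-s)h(t)\le0$. Therefore the finite nonnegative number
$$\kappa_0:=\inf_{\sigma<t\le1}\frac{-h(t)}{t-\sigma}$$
satisfies $h(s)\le\kappa_0(\sigma-s)$ on the whole of $[0,1]$. Since $U_p(s,1-s)=p^*(\sigma-s)$, statement 3) follows by homogeneity. $\blacksquare$

**Theorem 5.2.** *For $1<p<\infty$ and $u\in W_0^{1,p}(\mathcal O;\mathbb R^n)$, we have*
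$$\|Au\|_p\le(p^*-1)\|E_\theta u\|_p,\tag{5.1}$$
*and the constant is best possible. The inequality remains true with $Gu$ in place of $Au$.*

*Proof.* We use Burkholder's elementary inequality [B2]
$$y^p-(p^*-1)^px^p\le p\,(1-1/p^*)^{p-1}\,U_p(x,y),\qquad x,y\ge0.$$
With Theorem 3.1, it gives the estimate for $Gu$, and hence (5.1). Conversely, suppose that (5.1) holds with a constant $C$. Then (4.2) for $H=y^p-C^px^p$ and $\nu=\delta_{1/p^*}$ gives $C\ge p^*-1$. $\blacksquare$

**Remark 5.1.** In the special case $n=2$, $\theta=1$, the estimate for $Gu$ reads $\|\partial u\|_p\le(p^*-1)\|\bar\partial u\|_p$ in complex notation. This is the inequality conjectured in [Iw].

### 5.2 The full gradient

We define $K_p:=\sqrt{1+(p-1)^2}$ for $p\ge2$, and
$$K_p:=\Bigg(1+\max_{t\ge1/(p-1)}\ \frac{(1+t^2)^{p/2}-1}{1+\big((p-1)t-1\big)(1+t)^{p-1}}\Bigg)^{1/p}\qquad\text{for }1<p<2.\tag{5.2}$$
The proof below shows that the maximum is attained.

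**Theorem 5.3.** 1) *For $1<p<\infty$ and $u\in W_0^{1,p}(\mathcal O;\mathbb R^n)$, we have*
$$\|Du\|_p\le K_p\|E_\theta u\|_p,\tag{5.3}$$
*and the constant is best possible.*

2) *Let $1<p<2$ and $z:=1/(p-1)$. Then $K_p\ge\sqrt{1+z^2}$, with equality if and only if*
$$z(1+z)^{2-p}+(1+z^2)^{1-p/2}\le1+z^2.\tag{5.4}$$

*Proof.* 1) If (5.3) holds with a constant $C$, then Proposition 4.1 gives (4.2) for
$$H_C(x,y):=(x^2+y^2)^{p/2}-C^px^p.$$

Let $p\ge2$. The choice $\nu=\delta_{1/p}$ gives $C\ge K_p$. On the other hand, (2.1), the triangle inequality in $L^{p/2}$ and Theorem 5.2 yield
$$\|Du\|_p^2\le\|E_\theta u\|_p^2+\|Gu\|_p^2\le K_p^2\|E_\theta u\|_p^2.$$

Now let $1<p<2$, so that $z=p^*-1>1$. Put
$$a(t):=(1+t^2)^{p/2}-1,\qquad b(t):=1+(p-1)U_p(1,t),\qquad r:=a/b.$$
Thus $r$ is the fraction in (5.2). We have $a(0)=b(0)=0$, $b(z)=1$, and, for $t>0$,
$$b'(t)=p(p-1)\,t(1+t)^{p-2}>0,\qquad\rho(t):=\frac{a'(t)}{b'(t)}=z\Big(\frac{(1+t)^2}{1+t^2}\Big)^{1-p/2}.$$
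The function $\rho$ increases on $(0,1]$, decreases on $[1,\infty)$, and satisfies $\rho(1/t)=\rho(t)$.

Since $\rho>z$, we have $r>z$, while $r(t)\to z$ as $t\to\infty$. Hence $r$ attains its maximum over $[z,\infty)$ at some point $t_0$. Put $\kappa:=\rho(t_0)$. From $r'=(\rho-r)b'/b$ we see that $\kappa\le r(t_0)$, with equality if $t_0>z$.

The function $\psi:=a-\kappa b$ has derivative $(\rho-\kappa)b'$. It therefore decreases on $[0,1/t_0]$, increases on $[1/t_0,t_0]$, and decreases afterwards. Moreover,
$$\psi(0)=0\le b(t_0)\big(r(t_0)-\kappa\big)=\psi(t_0),$$
so $\psi\le\psi(t_0)$ everywhere. Either $b(t_0)=1$ or $\kappa=r(t_0)$, and in both cases $\psi(t_0)=r(t_0)-\kappa$. We obtain
$$a(t)\le r(t_0)+\kappa\,(b(t)-1),\qquad t\ge0.\tag{5.5}$$
By homogeneity and continuity, this means that
$$(x^2+y^2)^{p/2}\le K_p^p\,x^p+\kappa(p-1)\,U_p(x,y),\qquad x,y\ge0.$$
Inequality (5.3) now follows from (2.1) and Theorem 3.1.

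For the lower bound, fix $t\ge z$. Let $\nu$ have atoms at $1/(1+t)$ and $1$, with weights proportional to $(1+t)^p$ and $b(t)-1$, respectively. Its mean is
$$\frac{(1+t)^{p-1}+b(t)-1}{(1+t)^p+b(t)-1}=\frac{p-1}p=\frac1{p^*}.$$
For this $\nu$ and $H_C$, inequality (4.2) becomes $a(t)+(1-C^p)\,b(t)\le0$. Thus $C^p\ge1+r(t)$ for all $t\ge z$, that is, $C\ge K_p$.

2) We have $1+r(z)=(1+z^2)^{p/2}$, which gives the stated lower bound. Condition (5.4) is equivalent to $\rho(z)\le r(z)$. If it fails, then $r'(z)>0$ and the bound is strict.

If it holds, the derivation of (5.5) applies with $z$ in place of $t_0$ and $\kappa=\rho(z)$. For $t\ge z$ we have $b(t)\ge1$, and so $a(t)\le r(z)b(t)$. The maximum in (5.2) is then attained at $z$. $\blacksquare$

**Remark 5.2.** Both regimes occur. For $p=3/2$, condition (5.4) reads $2\sqrt3+5^{1/4}\le5$, which is true, so $K_{3/2}=\sqrt5$. For $p=2-\eta$, the left side of (5.4) minus the right side equals
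$$\big(\tfrac32\log2-1\big)\eta+O(\eta^2),$$
which is positive for small $\eta>0$. Thus the formula $\sqrt{1+(p^*-1)^2}$ is false just below $p=2$. Condition (5.4) is the one found for martingale transforms in [Iv].

### 5.3 The case $p=1$

**Theorem 5.4.** *For $u\in W_0^{1,1}(\mathcal O;\mathbb R^n)$ and $\lambda>0$, we have*
$$\lambda\,|\{|Du|>\lambda\}|\le2\|E_\theta u\|_1.$$
*The constant $2$ is best possible, even if $Du$ is replaced by $Au$.*

*Proof.* By scaling, density and Fatou's lemma, we may take $\lambda=1$ and $u\in C_0^\infty$. The definition of $\Lambda$ shows that
$$\mathbf 1_{\{x+y>1\}}\le\Lambda(x,y)+2x.$$
By (2.1), $|Du|\le|E_\theta u|+|Gu|$. The estimate therefore follows from the first inequality in (3.4).

For sharpness, take $\varepsilon=1$ in Section 4.1. Split $\delta_0$ equally between the points $\pm(1,0)$. Then split $\pm(1,0)$ between $\pm(1,-1)$ and $\pm(1,3)$, in the proportions $3/4$ and $1/4$. For this laminate $|M^{\rm a}|=2$ at every atom, and the mean of $|M^{\rm s}|$ equals $1$. It remains to apply Lemma 4.1 and to let first $\delta\downarrow0$ and then $\lambda\uparrow2$. $\blacksquare$

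### 5.4 Two consequences

The first consequence concerns other boundary conditions.

**Corollary 5.1.** *Inequalities (5.1) and (5.3) hold, with the same best constants, for $W^{1,p}$ fields on a flat torus, and for $W^{1,p}$ fields on a rectangular box whose normal component vanishes on the boundary.*

*Proof.* Theorem 3.1 was proved on a torus, so the upper bounds hold there. A field on a box is extended by reflections in the faces, its normal component being odd and its tangential components even. The extension is a periodic $W^{1,p}$ field, and the reflections preserve $|Du|$, $|Au|$ and $|E_\theta u|$. The constants cannot be lowered, because fields supported in a small cube are admissible in both cases. $\blacksquare$

The second concerns the geometric rigidity estimate of [FJM] in the plane. For $p=2$, the constant $\sqrt2$ was found in [LM].

**Corollary 5.2.** *Let $n=2$ and $1<p<\infty$. For $u\in W_0^{1,p}(\mathcal O;\mathbb R^2)$, we have*
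$$\|Du\|_p\le K_p\,\big\|\operatorname{dist}\big(I+Du,\,SO(2)\big)\big\|_p,$$
*and the constant is best possible.*

*Proof.* The orthogonal projection onto the trace-free symmetric matrices annihilates $SO(2)$. Hence $|E_1u|\le\operatorname{dist}(I+Du,SO(2))$, and we apply (5.3) with $\theta=1$.

For $u\in C_0^\infty$, we have $\operatorname{dist}(I+tDu,SO(2))=t|Eu|+O(t^2)$ uniformly as $t\downarrow0$. So any admissible constant is also admissible in (5.3) with $\theta=0$. $\blacksquare$

## References

[BM] A. Baernstein II, S. Montgomery-Smith, Some conjectures about integral means of $\partial f$ and $\bar\partial f$, in: *Complex Analysis and Differential Equations* (Uppsala, 1997), 1999.

[BJV] N. Boros, P. Janakiraman, A. Volberg, Perturbation of Burkholder's martingale transform and Monge–Ampère equation, *Adv. Math.* 230 (2012).

[BSV] N. Boros, L. Székelyhidi Jr., A. Volberg, Laminates meet Burkholder functions, *J. Math. Pures Appl.* 100 (2013).

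[Br] H. Brezis, Solutions with compact support of variational inequalities, *Russian Math. Surveys* 29 (1974).

[B1] D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, *Ann. Probab.* 12 (1984).

[B2] D. L. Burkholder, Explorations in martingale theory and its applications, in: *Lecture Notes in Math.* 1464, Springer, 1991.

[C] G. Cassese, Korn's inequality from the viewpoint of calculus of variations, preprint, 2026.

[CFM] S. Conti, D. Faraco, F. Maggi, A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions, *Arch. Ration. Mech. Anal.* 175 (2005).

[F] K. O. Friedrichs, On the boundary-value problems of the theory of elasticity and Korn's inequality, *Ann. of Math.* 48 (1947).

[FJM] G. Friesecke, R. D. James, S. Müller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, *Comm. Pure Appl. Math.* 55 (2002).

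[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[H] C. O. Horgan, Korn's inequalities and their applications in continuum mechanics, *SIAM Rev.* 37 (1995).

[Iv] P. Ivanisvili, Inequality for Burkholder's martingale transform, *Anal. PDE* 8 (2015).

[Iw] T. Iwaniec, Extremal inequalities in Sobolev spaces and quasiconformal mappings, *Z. Anal. Anwendungen* 1 (1982).

[K] T. Kato, Schrödinger operators with singular potentials, *Israel J. Math.* 13 (1972).

[LM] M. Lewicka, S. Müller, On the optimal constants in Korn's and geometric rigidity estimates, in bounded and unbounded domains, under Neumann boundary conditions, *Indiana Univ. Math. J.* 65 (2016).

[MS] S. Müller, V. Šverák, Convex integration for Lipschitz mappings and counterexamples to regularity, *Ann. of Math.* 157 (2003).

[O] D. Ornstein, A non-inequality for differential operators in the $L_1$ norm, *Arch. Ration. Mech. Anal.* 11 (1962).

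[OSS] Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type (1,1) bound for the vector Riesz transform, preprint, 2026.

[S] V. Šverák, Examples of rank-one convex functions, *Proc. Roy. Soc. Edinburgh Sect. A* 114 (1990).
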